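\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\Q{{\mathbf{Q}}}
\newcommand\F{{\mathbf{F}}}
\newcommand\cI{{\mathcal{I}}}
\newcommand\cD{{\mathcal{D}}}
\newcommand\cK{{\mathcal{K}}}
\newcommand\cL{{\mathcal{L}}}
\newcommand\cR{{\mathcal{R}}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
  \newtheorem{proposition}{Proposition}
  \newtheorem{lemma}{Lemma}
\theoremstyle{remark}
  \newtheorem*{remarks}{Remarks}
  \newtheorem{example}{Example}

\begin{document}

\title{Cubic Weyl sums and quadratic irrationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\sum_{n\leq N}e(\alpha n^3)\ll N^{5/7+\epsilon}$ for every real quadratic irrational $\alpha$, a bound which Heath-Brown obtained under the $abc$ conjecture. We also obtain a power saving over Weyl's exponent $3/4$ for all real cubic polynomials with leading coefficient $\alpha$, uniformly in the other coefficients.
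\end{abstract}

\maketitle

\section{Introduction}

For real numbers $\alpha,\beta,\gamma$ and a positive integer $N$, let
\[
S(\alpha,\beta,\gamma;N)=\sum_{n=1}^N e(\alpha n^3+\beta n^2+\gamma n),
\]
where $e(x)=e^{2\pi ix}$. The basic estimate for this sum comes from Weyl's differencing method of 1916 \cite{weyl}; see \cite[Lemma 2.4]{vaughan}.

\begin{theorem}[Weyl's inequality]\label{th:weyl}
If $(a,q)=1$ and $|\alpha-a/q|\leq q^{-2}$, then
\[
S(\alpha,\beta,\gamma;N)\ll_\epsilon N^{1+\epsilon}\left(q^{-1}+N^{-1}+qN^{-3}\right)^{1/4}.
\]
\end{theorem}

For a quadratic irrational $\alpha$ this gives $O(N^{3/4+\epsilon})$, which is the most that the inequality ever yields. It is an old problem to lower the exponent $3/4$. Kerr \cite{kerr} has improved on Weyl differencing for certain short ranges of summation. For quadratic irrationals, Heath-Brown \cite{hb3} found the following conditional result.

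\begin{theorem}[Heath-Brown]\label{th:hb}
Assume the $abc$ conjecture. Then every real quadratic irrational $\alpha$ satisfies
\[
S(\alpha,0,0;N)\ll_{\alpha,\epsilon}N^{5/7+\epsilon}.
\]
\end{theorem}

He approximates $\alpha$ by a fraction whose denominator has only small prime factors, and then applies the $q$-analogue of van der Corput's method. The $abc$ conjecture serves to make the denominator almost squarefree. For quartic sums a shorter process suffices, and Heath-Brown later obtained an unconditional improvement in that case \cite{hb4}. The cubic bound remained conditional.

Our first result removes the hypothesis from Theorem \ref{th:hb}, with no loss in the exponent.

\begin{theorem}\label{th:odd}
Let $\alpha$ be a real quadratic irrational. Then
\[
S(\alpha,0,\gamma;N)\ll_{\alpha,\epsilon}N^{5/7+\epsilon}
\]
uniformly in $\gamma\in\R$.
\end{theorem}

The quadratic coefficient causes a separate difficulty. The denominator $q$ in this method has size $N^{3/2}$, so a typical $\beta$ is not within $O(N^{-2})$ of any fraction $b/q$. Our second result covers all $\beta$.

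\begin{theorem}\label{th:general}
Let $\alpha$ be a real quadratic irrational, and let $\delta=1/30000$. Then
\[
S(\alpha,\beta,\gamma;N)\ll_{\alpha}N^{3/4-\delta}
\]
uniformly in $\beta,\gamma\in\R$.
\end{theorem}

\begin{example}
By Theorem \ref{th:odd},
\[
\sum_{n\leq N}e(\sqrt2\,n^3)\ll_\epsilon N^{5/7+\epsilon}.
\]
\end{example}

\begin{example}
Translating the variable does not change the leading coefficient. Hence Theorem \ref{th:general} gives
\[
\sum_{X<n\leq X+N}e(\sqrt2\,n^3)\ll N^{3/4-\delta}
\]
for all $X$, with an absolute implied constant.
\end{example}

\begin{remarks} $ $
\begin{itemize}
\item We use only that $\alpha=a/q+O(N^{-3})$ for a reduced fraction with $q\asymp N^{3/2}$ such that every prime power dividing $q$ is at most a small power of $q$. We do not lower the exponent $3/4$ for arbitrary $\alpha$ on the minor arcs.
\item The value of $\delta$ has not been optimized.
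\end{itemize}
\end{remarks}

For $(a,q)=1$, define the Airy sum
\[
\Ai(m;a,q)=q^{-1/2}\sum_{x\bmod q}e\left(\frac{ax^3+mx}{q}\right).
\]
Theorem \ref{th:odd} will be deduced from the following estimate, in which $q$ need not be squarefree.

\begin{theorem}\label{th:airy}
For every $\epsilon>0$ there is an $\eta>0$ with the following property. Suppose that $(a,q)=1$ and that every prime power dividing $q$ is at most $q^\eta$. Then
\[
\sum_{m\in\cI}\Ai(m;a,q)\ll_\epsilon q^{13/42+\epsilon}
\]
for every interval $\cI$ containing at most $q^{1/3}$ integers.
\end{theorem}

The construction of the denominators, and the use of Poisson summation followed by two differencing steps and completion, are Heath-Brown's \cite{hb3}. These steps lead to a complete sum in three variables. To a prime power modulus, this sum does not always exhibit square-root cancellation, because its critical points may be degenerate. The new ingredient in Theorem \ref{th:airy} is that such degeneracy forces the two differencing parameters into a few residue classes. The parameters are very short, but they turn out to be just long enough to recover square-root cancellation on average (Proposition \ref{prop:average}).

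For Theorem \ref{th:general} we first difference along a divisor of $q$ slightly smaller than $N^{1/2}$. Poisson summation then produces a sum over the lattice points in a thin strip, whose slope depends on $\beta$, and a small power saving in this sum is enough. We obtain it by repeated differencing along lines, in the manner of Graham and Ringrose \cite{gr}.

The approximations to $\alpha$ are constructed in Section \ref{sec:denom}. Section \ref{sec:lemmas} contains a $p$-adic stationary phase estimate and some standard tools. We treat the complete sums in Section \ref{sec:corr} and prove Theorem \ref{th:airy} in Section \ref{sec:airy}. Theorems \ref{th:odd} and \ref{th:general} follow in Sections \ref{sec:odd} and \ref{sec:general}.

\medskip
\noindent\textbf{Notation.} Implied constants may depend on $\alpha$, $\epsilon$ and $\eta$, and $\epsilon>0$ may change from line to line. A bar over a residue denotes its inverse. We call a positive integer \emph{admissible} if it has no prime factor below $17$. When a prime $p$ is fixed, $\ord$ is the $p$-adic valuation, $\psi$ is the character of $\Q_p$ with $\psi(b/p^\kappa)=e(b/p^\kappa)$ for $b\in\Z$, and $\Z_p$ has measure $1$. We freely use the divisor bound and its consequence $\sum_{1\leq l\leq L}(l,r)\ll Lr^\epsilon$.

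\section{On approximations to quadratic irrationals}\label{sec:denom}

The next lemma is a form of \cite[Theorem 3]{hb3}. We give the proof because we need to control prime powers as well as primes.

\begin{lemma}\label{lem:denom}
Let $\alpha$ be a real quadratic irrational and let $\eta>0$. For every sufficiently large $N$ there are coprime integers $a,q$ such that $q\asymp N^{3/2}$, $\alpha-a/q\ll N^{-3}$, and every prime power dividing $q$ is at most $q^\eta$.
\end{lemma}

\begin{proof}
Write $\alpha=(b+c\sqrt D)/f$ with integers $b,c,f,D$ and $f>0$. Let $u>1$ be a unit of norm $1$ in $\Z[\sqrt D]$, and put $u^n=x_n+y_n\sqrt D$. Let $a/q$ be the fraction $(by_n+cx_n)/(fy_n)$ in lowest terms. Since $(x_n,y_n)=1$, the cancelled factor divides $fc$. Therefore
\[
q\mid fy_n,\qquad q\asymp u^n,\qquad \alpha-a/q\ll u^{-2n}.
\]
Fix $k$ with $\varphi(k)\leq\eta k/2$, and choose $n=mk$ with $u^n\asymp N^{3/2}$. In terms of the homogeneous cyclotomic polynomials,
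\[
y_n=y_m\prod_{j\mid k,\ j>1}\Phi_j(u^m,u^{-m}).
\]
Each factor is a rational integer of size $O(u^{m\varphi(k)})$. A common divisor of two of the factors divides both $\Phi_i(u^{2m},1)$ and $\Phi_j(u^{2m},1)$ in $\Z[\sqrt D]$, for two distinct divisors $i,j$ of $k$. It therefore divides the resultant of $\Phi_i$ and $\Phi_j$, and so is bounded. It follows that every prime power dividing $fy_n$ is $O(u^{m\varphi(k)})=O(q^{\eta/2})$.
\end{proof}

Let $w(x)=e^{-\pi x^2}$. With $a/q$ as in Lemma \ref{lem:denom}, set
\[
S^*(\beta,\gamma)=\sum_{n\in\Z}w(n/N)\,e\left(\frac{an^3}{q}+\beta n^2+\gamma n\right).
\]
The function $1_{[1,N]}(n)\,e((\alpha-a/q)n^3)/w(n/N)$ has bounded total variation, so its Fourier transform at $\theta\in[-1/2,1/2]$ is $O(\min(N,|\theta|^{-1}))$. Fourier inversion now gives
\begin{equation}\label{eq:smooth}
S(\alpha,\beta,\gamma;N)\ll(\log N)\sup_{\gamma'\in\R}|S^*(\beta,\gamma')|.
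\end{equation}

\section{Preparatory lemmas}\label{sec:lemmas}

We use Weil's bound in the following form; see \cite{weil,perelmuter}.

\begin{lemma}\label{lem:weil}
Let $p\geq17$. Let $G\in\F_p(y)$ be non-constant, with numerator and denominator of degree at most $16$, and let $H\in\F_p[y]$ have degree at most $16$. Then
\[
\sum_y\left(\frac{H(y)}{p}\right)e\left(\frac{G(y)}{p}\right)\ll p^{1/2},
\]
where $y$ runs over the points of $\F_p$ that are not poles of $G$.
\end{lemma}

For prime powers we need an estimate which also records why a sum is large. Estimates of this kind go back to Hua; compare \cite{cz} and, for real oscillatory integrals, \cite[Chapter 1]{ack}.

\begin{lemma}\label{lem:phase}
Let $p\geq17$ and $\kappa\geq1$. Let $G$ be a quotient of two polynomials in $\Z_p[y]$ of degree at most $16$, whose reduction modulo $p$ is defined and non-constant. Let $\Omega\subset\Z_p$ be the set on which the denominator is a unit, and let $\chi(y)$ be the Legendre symbol of a polynomial of degree at most $16$. Put $G_i=G^{(i)}/i!$ and
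\[
I=\int_\Omega\chi(y)\,\psi(G(y)/p^\kappa)\,dy.
\]
Then either $I\ll p^{-\kappa/2}$, or there are $y_0\in\Omega$ and integers $\nu,\rho\geq1$ such that
\begin{equation}\label{eq:phase}
I\ll p^{(\nu-\kappa)/2},\qquad \nu+2\rho\leq\kappa,\qquad \ord G_i(y_0)\geq\nu+(2-i)\rho\quad(i\geq1).
\end{equation}
In both cases $I\ll p^{-\kappa/16}$. The implied constants are absolute.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:weil} we may assume that $\kappa\geq2$. For each $y_0\in\Omega$, all the $G_i(y_0)$ lie in $\Z_p$. Since the reduction of $G$ is non-constant, $G_{i_0}(y_0)$ is a unit for some $1\leq i_0\leq16$.

Call a disc $\cD=y_0+p^\rho\Z_p\subset\Omega$, with $\rho\geq1$, \emph{flat} if
\[
\ord G_i(y_0)+i\rho\geq\kappa-1\qquad(i\geq1).
\]
This does not depend on the choice of center, and it holds whenever $\rho\geq\kappa-1$. Thus the maximal flat discs partition $\Omega$. On such a disc, $\chi$ is constant and
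\[
\psi(G(y_0+p^\rho z)/p^\kappa)=\psi(G(y_0)/p^\kappa)\,e(P(z)/p)
\]
for a polynomial $P\in\F_p[z]$ with $P(0)=0$. As $i_0\rho\geq\kappa-1$, we have $\deg P\leq16$.

If $\deg P=1$, the disc contributes nothing to $I$. If $P=0$, put $\nu=\kappa-2\rho$, and if $\deg P\geq2$, put $\nu=\kappa-1-2\rho$. In these two cases the disc contributes $O(p^{(\nu-\kappa)/2})$, by the trivial bound and by Lemma \ref{lem:weil} respectively, and the last two conditions in (\ref{eq:phase}) hold. We will show that at most $31$ maximal flat discs have $\deg P\neq1$. The dichotomy then follows on choosing among them the one with the largest $\nu$.

Let $\cD$ be a maximal flat disc, and suppose that $G'$ has no zero in
\[
\cD^+=\{y\in\overline{\Q}_p:\ord(y-y_0)>\rho-1\}.
\]
Put $m=\ord G_1(y_0)+\rho-1$. The Newton polygon of $G'(y_0+z)$ shows that
\begin{equation}\label{eq:newton}
\ord G_i(y_0)+i(\rho-1)\geq m
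\end{equation}
for $1\leq i\leq16$. In particular $m\leq i_0(\rho-1)$, so (\ref{eq:newton}) holds for $i>16$ too. If $\rho\geq2$, maximality gives $m\leq\kappa-2$. If $\rho=1$, then $m=0\leq\kappa-2$. On the other hand, flatness gives $m\geq\kappa-2$. Hence $\ord G_i(y_0)+i\rho\geq\kappa-2+i$, with equality when $i=1$, and $\deg P=1$.

The discs $\cD^+$ are pairwise disjoint, since discs which meet are nested and $\cD^+\cap\Q_p=\cD$. As $G'$ has at most $31$ zeros, the dichotomy is proved. Finally, (\ref{eq:phase}) with $i=i_0$ gives $\nu\leq14\rho$. Thus $\nu\leq7\kappa/8$, which yields the last assertion.
\end{proof}

The Airy sums are real. For coprime $r,s$, the Chinese remainder theorem gives
\begin{equation}\label{eq:crt}
\Ai(m;a,rs)=\Ai(m;as^2,r)\Ai(m;ar^2,s).
\end{equation}

\begin{lemma}\label{lem:moments}
Let $s$ be admissible, let $(a,s)=1$, and let $\cI$ be an interval containing at most $M$ integers. Then
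\[
\sum_{m\in\cI}\Ai(m;a,s)^{2j}\ll s^\epsilon(M+s^{j/3})\qquad(j=1,2).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:phase} to $G=by^3+my$, where $p\nmid b$. In (\ref{eq:phase}), the conditions for $i=3,2,1$ give in turn $\nu\leq\rho$, $p^\nu\mid y_0$ and $p^{2\nu}\mid m$. Also $3\nu\leq\kappa$. By (\ref{eq:crt}), it follows that $\Ai(m;a,s)\ll s^\epsilon E^{1/2}$ for some $E$ with $E^2\mid m$ and $E^3\mid s$. The sum in question is therefore
\[
\ll s^\epsilon\sum_{E^3\mid s}E^j(ME^{-2}+1)\ll s^\epsilon(M+s^{j/3}).\qedhere
\]
\end{proof}

We finish with the usual differencing inequality and a device for inserting Gaussian weights.

\begin{lemma}\label{lem:vdc}
Let $\phi,u$ be functions on $\Z$ bounded by $1$. Suppose that $\phi$ has period $s$ and that $u$ is supported on an interval containing at most $Y$ integers. If $J$ is a positive integer with $Js\leq Y$, then
\[
\Big|\frac1Y\sum_y\phi(y)u(y)\Big|^2\ll\frac1J+\max_{1\leq j\leq J}\Big|\frac1Y\sum_yu(y+js)\overline{u(y)}\Big|.
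\]
\end{lemma}

\begin{proof}
We have $J\sum_y\phi(y)u(y)=\sum_y\phi(y)\sum_{j=1}^Ju(y+js)$. At most $2Y$ values of $y$ contribute on the right, and we apply the Cauchy--Schwarz inequality in $y$.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $Y\geq1$. Suppose that $|\sum_{y\in\cI}u(y)|\leq\Delta$ for every interval $\cI$ containing at most $Y$ integers. Then, for $A>0$ and $y_0\in\R$,
\[
\sum_ye^{-A(y-y_0)^2}u(y)\ll(1+A^{-1/2}Y^{-1})\Delta.
\]
\end{lemma}

\begin{proof}
Write the weight as the integral over $0<z<1$ of the indicator function of the interval $A(y-y_0)^2<\log(1/z)$, and subdivide each of these intervals.
\end{proof}

\section{A correlation estimate}\label{sec:corr}

Throughout this section $r$ is admissible and $(c,r)=1$. Define
\[
C_r(c;t,l,k)=r^{-3/2}\sum_{u,v,z\bmod r}e\left(\frac{c\,(2uvz+t(u^2+v^2+z^2)+2lu+kv)}{r}\right).
\]
For coprime $r_1,r_2$ we have
\begin{equation}\label{eq:crt2}
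C_{r_1r_2}(c;t,l,k)=C_{r_1}(c\bar r_2;t,l,k)\,C_{r_2}(c\bar r_1;t,l,k).
\end{equation}
These sums describe the fourfold correlations of Airy sums.

\begin{lemma}\label{lem:identity}
Let $F(m)=\Ai(m;b,r)$ with $(b,r)=1$, and put $c=12b$. Then
\[
\Big|\sum_{m\bmod r}F(m+l+k)F(m+l)F(m+k)F(m)e(-tm/r)\Big|=r^{1/2}\,|C_r(c;\bar4t,\bar cl,2\bar ck)|.
\]
Moreover,
\begin{equation}\label{eq:zero}
C_r(c;0,l,k)\ll r^{-1/2+\epsilon}(l,r)(k,r).
\end{equation}
\end{lemma}

\begin{proof}
On expanding the four factors, the sum over $m$ becomes
\[
\frac1r\sum_{x_1+x_2+x_3+x_4\equiv t}e\left(\frac{b(x_1^3+x_2^3+x_3^3+x_4^3)+l(x_1+x_2)+k(x_1+x_3)}{r}\right).
\]
Put $s=\bar4t$ and substitute
\[
(x_1,x_2,x_3,x_4)=(s+u+v+z,\ s+u-v-z,\ s-u+v-z,\ s-u-v+z).
\]
Then $\sum x_i^3=4s^3+12s(u^2+v^2+z^2)+24uvz$, and the identity follows.

Next, summing over $z$ gives
\[
C_r(c;0,l,k)=r^{-1/2}\sum_{uv\equiv0}e(c(2lu+kv)/r).
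\]
Group the terms according to $d=(u,r)$. The sum over $v$ is $d$ if $d\mid k$, and is $0$ otherwise. The sum over $u$ is a Ramanujan sum of absolute value at most $(l,r)$. This proves (\ref{eq:zero}).
\end{proof}

We now locate the large values of $C_r$ when $r$ is a prime power.

\begin{proposition}\label{prop:local}
Let $p\geq17$, $\kappa\geq1$ and $p\nmid c$. There are sets $\cL_\mu(t)$, each contained in at most $4$ residue classes modulo $p^\mu$, and sets $\cK_\nu(t,l)$, each contained in at most $24\kappa$ residue classes modulo $p^{\lceil\nu/2\rceil}$, such that the following holds. For all integers $t,l,k$, we have
\[
C_{p^\kappa}(c;t,l,k)\ll\kappa\,(t,p^\kappa)\,(l,p^\kappa)^{1/2}\,p^{\nu/2}
\]
for some integers $\mu,\nu$ satisfying
\[
0\leq\mu\leq\nu\leq\kappa/2,\qquad3\nu\leq\kappa+2\mu,\qquad l\in\cL_\mu(t),\qquad k\in\cK_\nu(t,l).
\]
\end{proposition}

\begin{proof}
We take $\cL_0(t)=\cK_0(t,l)=\Z$. By periodicity we may assume that $1\leq t,l\leq p^\kappa$. Put $\tau=\ord t$ and $\lambda=\ord l$. We will split the sum into $O(\kappa)$ pieces and bound each by $O(p^{\tau+\lambda/2+\nu/2})$, with a pair $\mu,\nu$ as in the statement. It then suffices to take the pair with the largest $\nu$.

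\medskip
\noindent\textbf{Step 1: reduction to one variable.}
The substitution $u=x+x'$, $z=x-x'$ gives
\begin{equation}\label{eq:JJ}
C_{p^\kappa}(c;t,l,k)=p^{3\kappa/2}\int_{\Z_p}J(t+v)J(t-v)\,\psi\big(c(tv^2+kv)/p^\kappa\big)\,dv,
\end{equation}
where
\[
J(h)=\int_{\Z_p}\psi\big(2c(hx^2+lx)/p^\kappa\big)\,dx.
\]
This is a normalized quadratic Gauss sum. Suppose that $\ord h=j<\kappa$. Then $J(h)=0$ if $j>\lambda$, and otherwise
\[
J(h)=\zeta_j\,p^{(j-\kappa)/2}\left(\frac{hp^{-j}}{p}\right)^{\kappa-j}\psi\left(-\frac{cl^2}{2hp^\kappa}\right),
\]
where $|\zeta_j|=1$ and $\zeta_j$ depends on $h$ only through $j$.

Let $\sigma$ be the larger of $\ord(t+v)$ and $\ord(t-v)$. The smaller one is then $\sigma'=\min(\sigma,\tau)$. The $v$ with $\sigma\geq\kappa$ have measure at most $2p^{-\kappa}$ and satisfy $|J(t+v)J(t-v)|\leq p^{(\tau-\kappa)/2}$. They contribute $O(p^{\tau/2})$ to (\ref{eq:JJ}), which is acceptable with $\mu=\nu=0$.

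Now fix $\sigma<\kappa$. We may assume that $\sigma\leq\lambda$, since the integrand vanishes otherwise. Put
\[
a_0=2tp^{-\sigma'},\qquad b_0=p^{\sigma-\sigma'},\qquad U(y)=y(a_0+b_0y),
\]
and let $\Omega$ be the set of $y\in\Z_p$ for which $U(y)$ is a unit. At least one of $a_0,b_0$ is a unit. The $v$ with this value of $\sigma$ are given by $v=\pm(t+p^\sigma y)$ with $y\in\Omega$, where we use only the plus sign if $\sigma\leq\tau$. Altogether this gives at most $2\kappa$ pieces. On each of them the phase in (\ref{eq:JJ}) is $cp^{-\kappa}$ times
\[
tv^2+kv+\frac{l^2t}{v^2-t^2}=\mathrm{constant}+tp^{2\sigma}y^2+\frac{l^2tp^{-\sigma-\sigma'}}{U(y)}+p^\sigma(2t^2\pm k)y.
\]
Write $tp^{2\sigma}=p^mA$ and $l^2tp^{-\sigma-\sigma'}=p^mB$, where $A,B\in\Z_p$ are not both divisible by $p$. Since $\lambda\geq\sigma$ and $\tau\geq\sigma'$, we have $\sigma\leq m\leq\tau+2\sigma$. Set
\[
R=1/U,\qquad k_0=p^{\sigma-m}(2t^2\pm k),\qquad G(y)=Ay^2+BR(y)+k_0y,
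\]
and
\[
I=\int_\Omega\chi(y)\,\psi\big(cG(y)/p^{\kappa-m}\big)\,dy,
\]
where $\chi$ is the appropriate Legendre symbol of $1$, $y$, $a_0+b_0y$ or $U(y)$. The contribution of our piece has absolute value
\begin{equation}\label{eq:piece}
p^{(\kappa-\sigma+\sigma')/2}|I|\leq p^{\tau+\lambda/2}\cdot p^{(\kappa-m)/2}|I|.
\end{equation}

If $m\geq\kappa$, the last factor is at most $1$. If $m<\kappa$ and $k_0\notin\Z_p$, translation of $y$ by $p^{\kappa-m}$ shows that $I=0$. In the remaining case we apply Lemma \ref{lem:phase} to $cG$, whose reduction is non-constant because $A$ or $B$ is a unit. Its first alternative is acceptable with $\mu=\nu=0$. Thus we may assume that (\ref{eq:piece}) is $O(p^{\tau+\lambda/2+\nu/2})$, where for some $y_0\in\Omega$ and $\nu,\rho\geq1$,
\begin{equation}\label{eq:degenerate}
\nu+2\rho\leq\kappa,\qquad\ord G_i(y_0)\geq\nu+(2-i)\rho\quad(i\geq1).
\end{equation}

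\medskip
\noindent\textbf{Step 2: the order of degeneracy.}
With $V=a_0+2b_0y$, we have $V^2-a_0^2=4b_0U$, and hence
\begin{equation}\label{eq:derivs}
R''=\frac{3V^2+a_0^2}{2U^3},\qquad R'''=-\frac{3V(V^2+a_0^2)}{U^4}.
\end{equation}
Since $G''(y_0)=2A+BR''(y_0)$ is divisible by $p$, the coefficient $B$ must be a unit. If $p\mid a_0b_0$, then (\ref{eq:derivs}) shows that $R'''$ is a unit throughout $\Omega$. If $p\nmid a_0b_0$, then $V(V^2+a_0^2)$ has only simple zeros modulo $p$. Consequently,
\begin{equation}\label{eq:simple}
G'''\text{ and }G''''\text{ have no common zero modulo $p$ in }\Omega.
\end{equation}

\medskip
\noindent\textbf{Step 3: the condition on $k$.}
The function $G''$ does not depend on $k$, and it has at most $6$ zeros modulo $p$ in $\Omega$. Let $j=\lceil\nu/2\rceil$. We claim that the solutions of $G''(y)\equiv0\pmod{p^\nu}$ in $\Omega$ occupy at most $12$ classes modulo $p^j$. If not, three solutions are congruent modulo $p$ and pairwise incongruent modulo $p^j$. The first and second divided differences of $G''$ at these points then have valuation at least $\nu-2(j-1)\geq1$. But modulo $p$ they are the values of $G'''$ and $G''''/2$, contrary to (\ref{eq:simple}).

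By (\ref{eq:degenerate}), $y_0$ is such a solution and $k_0\equiv-2Ay_0-BR'(y_0)\pmod{p^j}$. Since $m\geq\sigma$, this confines $k$ to at most $12$ classes modulo $p^j$, determined by $t$, $l$, $\nu$ and the piece. We let $\cK_\nu(t,l)$ be the union of these classes over all the pieces.

\medskip
\noindent\textbf{Step 4: the condition on $l$.}
If $\nu\leq\rho$, then $3\nu\leq\kappa$ and we take $\mu=0$. Otherwise put $\mu=\nu-\rho\geq1$, so that $3\nu=\nu+2\rho+2\mu\leq\kappa+2\mu$. By (\ref{eq:degenerate}),
\[
G''(y_0)\equiv G'''(y_0)\equiv0\pmod{p^\mu}.
\]
By (\ref{eq:simple}), $G_4(y_0)$ is a unit. Hence $\nu\leq2\rho$, and so $\nu\leq\kappa/2$.

Step 2 also shows that $p\nmid a_0b_0$. Thus $\sigma=\sigma'=\tau$ and $b_0=1$, and at $y_0$ we have $V\equiv0$ or $V^2\equiv-a_0^2\pmod{p^\mu}$. Correspondingly, (\ref{eq:derivs}) gives $R''(y_0)\equiv-32a_0^{-4}$ or $8a_0^{-4}\pmod{p^\mu}$. In particular $A$ is a unit. Since $B/(Aa_0^4)=l^2/(16t^4)$, the congruence for $G''(y_0)$ says that
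\[
l/t^2\in\Z_p^\times\qquad\text{and}\qquad(l/t^2)^2\equiv1\text{ or }-4\pmod{p^\mu}.
\]
These conditions define the required set $\cL_\mu(t)$.
\end{proof}

\begin{proposition}\label{prop:average}
Let $L,K\geq1$, and let $c,c_1,c_2$ be coprime to the admissible integer $r$. For every integer $t$,
\[
\sum_{1\leq l\leq L}\sum_{1\leq k\leq K}|C_r(c;t,c_1l,c_2k)|\ll r^\epsilon(t,r)\left(LK+Lr^{1/6}+L^{1/2}r^{1/4}\right).
\]
\end{proposition}

\begin{proof}
Apply (\ref{eq:crt2}) and Proposition \ref{prop:local}. To each pair $(l,k)$ they attach divisors $E=\prod p^\nu$ and $D=\prod p^\mu$ of $r$ such that
\[
C_r(c;t,c_1l,c_2k)\ll r^\epsilon(t,r)(l,r)^{1/2}E^{1/2},\qquad E^{1/2}\leq\min(r^{1/4},r^{1/6}D^{1/3}).
\]
There are $O(r^\epsilon)$ choices for $(D,E)$, and we fix one. Then $l$ lies in $O(r^\epsilon)$ classes modulo $D$. For each $l$, the variable $k$ lies in $O(r^\epsilon)$ classes to a modulus which is at least $E^{1/2}$. The sum of $E^{1/2}$ over these $k$ is thus $\ll r^\epsilon(K+E^{1/2})$. By the Cauchy--Schwarz inequality, the sum of $(l,r)^{1/2}$ over these $l$ is $\ll r^\epsilon L^{1/2}(L/D+1)^{1/2}$. Finally,
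\[
(K+E^{1/2})(LD^{-1/2}+L^{1/2})\ll LK+Lr^{1/6}+L^{1/2}r^{1/4}.\qedhere
\]
\end{proof}

\section{A bound for short sums of Airy sums}\label{sec:airy}

\begin{proof}[Proof of Theorem \ref{th:airy}]
Let $M=q^{1/3}$. By distributing the prime powers which exactly divide $q$, we can write $q=q_1q_2r$ with pairwise coprime factors, where $q_2r$ is admissible and
\[
q_1=M^{6/7+O(\eta)},\qquad q_2=M^{5/7+O(\eta)},\qquad r=M^{10/7+O(\eta)}.
\]
Put $L=M/q_1$ and $K=M/q_2$. By (\ref{eq:crt}), we have $\Ai(m;a,q)=F_1(m)F_2(m)F(m)$, where the factors are Airy sums to the moduli $q_1,q_2,r$. Let $T$ be the sum to be estimated.

Parseval's identity gives $\sum_{m\bmod q_1}F_1(m)^2=q_1$. We split $\cI$ into classes modulo $q_1$ and apply the Cauchy--Schwarz inequality. This gives
\[
T^2\leq q_1\Big(T_0+2\sum_{1\leq l\leq L}|T_l|\Big),
\]
where
\[
T_l=\sum_{m,\,m+lq_1\in\cI}F_2(m)F_2(m+lq_1)F(m)F(m+lq_1).
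\]
By Lemma \ref{lem:moments} with $s=q_2r$, we have $T_0\ll q^\epsilon M$.

The same lemma shows that $\sum_{m\bmod q_2}F_2(m)^2F_2(m+lq_1)^2\ll q^\epsilon q_2$. Splitting into classes modulo $q_2$, we therefore find that
\[
T_l^2\ll q^\epsilon q_2\Big(T_{l,0}+\sum_{1\leq k\leq K}|T_{l,k}|\Big),
\]
where
\[
T_{l,k}=\sum_{m\in\cI_{l,k}}F(m)F(m+lq_1)F(m+kq_2)F(m+lq_1+kq_2)
\]
for some interval $\cI_{l,k}\subset\cI$. Lemma \ref{lem:moments} gives $T_{l,0}\ll q^\epsilon(M+r^{2/3})\ll q^\epsilon M$, provided that $\eta$ is small. Combining these estimates, we obtain
\begin{equation}\label{eq:twice}
(T/M)^4\ll q^\epsilon\Big(\frac1{L^2}+\frac1K+\frac1{LKM}\sum_{1\leq l\leq L}\sum_{1\leq k\leq K}|T_{l,k}|\Big).
\end{equation}

We complete the sum $T_{l,k}$. By Lemma \ref{lem:identity}, there are $c,c_1,c_2$, coprime to $r$ and independent of $l$ and $k$, such that
\[
T_{l,k}\ll Mr^{-1/2}|C_r(c;0,c_1l,c_2k)|+r^{1/2}\sum_{1\leq|t|\leq r/2}\frac{|C_r(c;\bar4t,c_1l,c_2k)|}{|t|}.
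\]
Insert this into (\ref{eq:twice}), and apply (\ref{eq:zero}) and Proposition \ref{prop:average}. The result is
\[
(T/M)^4\ll q^\epsilon\left(\frac1{L^2}+\frac1K+\frac1r+\frac{r^{1/2}}{M}\Big(1+\frac{r^{1/6}}K+\frac{r^{1/4}}{KL^{1/2}}\Big)\right).
\]
Up to factors $M^{O(\eta)}$, we have
\[
L^2=K=Mr^{-1/2}=M^{2/7},\qquad r^{1/6}=M^{5/21},\qquad r^{1/4}=KL^{1/2}=M^{5/14}.
\]
Hence $T\ll M^{13/14+\epsilon+O(\eta)}$, and the theorem follows on taking $\eta$ sufficiently small.
\end{proof}

\section{The odd case}\label{sec:odd}

\begin{proof}[Proof of Theorem \ref{th:odd}]
Take $\eta$ from Theorem \ref{th:airy}, and then $a/q$ from Lemma \ref{lem:denom}. Since $w$ is its own Fourier transform, Poisson summation gives
\[
S^*(0,\gamma)=\frac N{q^{1/2}}\sum_{m\in\Z}w\left(\frac{m-\gamma q}{q/N}\right)\Ai(m;a,q).
\]
Here $q/N\asymp q^{1/3}$. By Theorem \ref{th:airy} and Lemma \ref{lem:gauss},
\[
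S^*(0,\gamma)\ll Nq^{-1/2+13/42+\epsilon}\ll N^{5/7+\epsilon}
\]
uniformly in $\gamma$. We conclude by (\ref{eq:smooth}).
\end{proof}

\section{The general case}\label{sec:general}

Let $N$ be large, and choose $a/q$ by Lemma \ref{lem:denom} with $\eta=10^{-6}$. We can write $q=dQ$, where $Q$ is admissible and $L=Q/N$ satisfies
\begin{equation}\label{eq:L}
N^{1/7000}\leq L\leq N^{1/6500}.
\end{equation}
Put $H=N/d$, so that $H\asymp N^{1/2}L$. For $s\mid Q$ and $(b,s)=1$, define
\[
\Phi_{s,b}(h,l)=\left(\frac hs\right)e\left(\frac{b\bar hl^2}{s}\right),
\]
with the value $0$ when $(h,s)>1$. We first show that this function oscillates along lines.

\begin{proposition}\label{prop:line}
Let $s\mid Q$ with $s\geq N$, and let $(b,s)=1$. Let $h(y)=h_0+h_1y$ and $l(y)=l_0+l_1y$ have integer coefficients, and put $D=h_0l_1-h_1l_0$. Suppose that $1\leq h_1\leq N^{1/4}$ and $(D,s)\leq L$. Then
\[
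\sum_{y\in\cI}\Phi_{s,b}(h(y),l(y))\,e(P(y))\ll N^{1/4+\epsilon}L^{-1}
\]
for every real polynomial $P$ of degree at most $3$ and every interval $\cI$ containing at most $N^{1/4}$ integers.
\end{proposition}

\begin{proof}
Call the sum $T$, and put $Y=N^{1/4}$ and $J=\lceil L^{16}\rceil$. Write $s=s_0s_1s_2s_3s_4$ with pairwise coprime factors, each at most $s^{1/5}q^\eta\leq N^{0.21}$. This can be done by assigning each prime power in turn to the factor that is currently smallest. Since $s/(s,h_1^3)\geq N^{1/4}$, we may number the factors so that
\begin{equation}\label{eq:s0}
s_0/(s_0,h_1^3)\geq N^{1/20}.
\end{equation}

By the Chinese remainder theorem, $\Phi_{s,b}=\prod_i\Phi_{s_i,b_i}$ with $(b_i,s_i)=1$. We apply Lemma \ref{lem:vdc} with the periods $s_1,\ldots,s_4$ in succession. This removes four of the factors, and the fourth difference of $P$ is zero. We obtain integers $1\leq j_1,\ldots,j_4\leq J$ such that
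\begin{equation}\label{eq:sixteen}
|T/Y|^{16}\ll\frac1J+\frac{s_0}Y+\Big|\frac1{s_0}\sum_{y\bmod s_0}\Psi(y)\Big|,
\end{equation}
where $\Psi$ is the fourth multiplicative difference of $\Phi_{s_0,b_0}(h(y),l(y))$ with steps $n_i=j_is_i$. The mean of $\Psi$ is a product of means to the prime power moduli $p^\kappa\,\|\,s_0$, which we now estimate.

From $h_1l(y)=l_1h(y)-D$ we see that
\[
\frac{l(y)^2}{h(y)}=\frac{l_1^2h(y)-2l_1D}{h_1^2}+\frac{D^2}{h_1^2h(y)}.
\]
The fourth difference of $1/x$ with indeterminate steps $z_1,\ldots,z_4$ has the form $z_1z_2z_3z_4\cR(x)$, where
\[
\cR(x)=\frac{\mathcal{N}(x,z)}{\prod_{\omega\in\{0,1\}^4}(x+\omega\cdot z)}
\]
and $\mathcal N$ is an integral form of degree $11$ with $\mathcal N(x,0)=24x^{11}$. Take $z_i=h_1n_i$. Then the fourth difference of $l(y)^2/h(y)$ is
\[
D^2h_1^2n_1n_2n_3n_4\,\cR(h(y)).
\]
Put $\kappa'=\kappa-\ord(D^2h_1^2j_1j_2j_3j_4)$. The mean to the modulus $p^\kappa$ is
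\[
I=\int_\Omega\chi(y)\,\psi\big(c\,\cR(h(y))/p^{\kappa'}\big)\,dy,
\]
where $c$ is a unit, $\Omega$ is the set on which the displayed denominator of $\cR(h(y))$ is a unit, and $\chi$ is the Legendre symbol of that denominator.

\medskip
\noindent\textbf{Case 1:} $p\nmid h_1$. The reduction of $\cR$ is non-constant, as its numerator and denominator have degrees $11$ and $16$. If $\kappa'\geq1$, then Lemma \ref{lem:phase} gives $I\ll p^{-\kappa'/16}$.

\medskip
\noindent\textbf{Case 2:} $p\mid h_1$. If $p\mid h_0$, then $\Omega$ is empty. Otherwise $\Omega=\Z_p$ and $\chi$ is constant. The reduction of $\cR$ is $24x^{-5}$, so $\cR'(h_0)$ is a unit. It follows that $y\mapsto(\cR(h(y))-\cR(h_0))/h_1$ is an isometry of $\Z_p$ onto itself. Hence $I=0$ if $\kappa'>\ord h_1$.

\medskip
In all other cases we use $|I|\leq1$. Multiplying these bounds and using (\ref{eq:s0}), we find that the last term in (\ref{eq:sixteen}) is
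\[
\ll N^\epsilon\left(\frac{(s_0,D^2h_1^3j_1j_2j_3j_4)}{s_0}\right)^{1/16}\ll N^\epsilon\left(L^{66}N^{-1/20}\right)^{1/16}\leq N^\epsilon L^{-16},
\]
because $L^{322}\leq N^{1/20}$ by (\ref{eq:L}). The other two terms in (\ref{eq:sixteen}) are at most $L^{-16}$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Split $S^*(\beta,\gamma)$ into classes modulo $2d$ and apply the Cauchy--Schwarz inequality. Two integers in the same class can be written uniquely as $n+dh$ and $n-dh$. Thus
\[
|S^*(\beta,\gamma)|^2\leq2d\sum_{h\in\Z}w(h/H)^2e(P(h))\sum_{n\in\Z}w(n/N)^2e\left(\frac{6ahn^2+\xi hn}{Q}\right),
\]
where $\xi=4\beta q$ and $P(h)=2ad^3h^3/q+2\gamma dh$. The term $h=0$ contributes $O(dN)$. By Poisson summation, the inner sum is
\[
\frac{N}{\sqrt2\,Q}\sum_{l\in\Z}\exp\left(-\frac{\pi(l-\xi h)^2}{2L^2}\right)\sum_{n\bmod Q}e\left(\frac{6ahn^2+ln}{Q}\right).
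\]
Let $g=(h,Q)$ and $s=Q/g$. The Gauss sum vanishes unless $g\mid l$. In that case it equals $(gQ)^{1/2}\Phi_{s,b}(h/g,l/g)$ times a number of modulus $1$ depending only on $a$ and $s$, where $b\equiv-\overline{24a}\pmod s$. Therefore
\begin{equation}\label{eq:sigma}
|S^*(\beta,\gamma)|^2\ll dN+\frac{dN}{Q^{1/2}}\sum_{g\mid Q}g^{1/2}|\Sigma_g|,
\end{equation}
where
\[
\Sigma_g=\sum_{h\neq0}\sum_lW(gh,gl)\,\Phi_{s,b}(h,l)\,e(P(gh))
\]
and
\[
W(h,l)=\exp\left(-\frac{2\pi h^2}{H^2}-\frac{\pi(l-\xi h)^2}{2L^2}\right).
\]

\medskip
\noindent\textbf{Claim:} For every $g\mid Q$, we have $\Sigma_g\ll N^\epsilon H/g$.

\medskip
If $g\geq L$, this is the trivial bound. Suppose then that $g<L$, so that $s>N$. By Dirichlet's theorem there are coprime integers $h_1,l_1$ with
\[
1\leq h_1\leq N^{1/4},\qquad|l_1-\xi h_1|\leq N^{-1/4}.
\]
Choose integers $h_2,l_2$ with $h_2l_1-h_1l_2=1$. Every point of $\Z^2$ can be written uniquely as
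\[
(h,l)=y(h_1,l_1)+D(h_2,l_2)\qquad(y,D\in\Z),
\]
and then $D=hl_1-h_1l$. Completing the square, we have
\[
W(gh,gl)=\exp\left(-A(y-\theta D)^2-BD^2\right)
\]
for some real $\theta$, where
\[
A=\frac{2\pi g^2h_1^2}{H^2}+\frac{\pi g^2(l_1-\xi h_1)^2}{2L^2},\qquad AB=\frac{\pi^2g^4}{H^2L^2}.
\]
Since $g<L$ and $H\asymp N^{1/2}L$, it follows that
\begin{equation}\label{eq:AB}
N^{1/4}\ll A^{-1/2}\ll H/g,\qquad(AB)^{-1/2}\ll HL/g^2.
\end{equation}
We may restore the terms with $h=0$ to $\Sigma_g$, since $\Phi_{s,b}$ vanishes there.

For a given $D$, the sum over $y$ is trivially $O(A^{-1/2}e^{-BD^2})$. Thus $D=0$ contributes $O(H/g)$. For any positive integer $f$, the sum of $e^{-BD^2}$ over the non-zero multiples $D$ of $f$ is $O(B^{-1/2}/f)$. Hence the $D\neq0$ with $(D,s)>L$ contribute
\[
\ll(AB)^{-1/2}\sum_{f\mid s,\ f>L}\frac1f\ll N^\epsilon H/g^2.
\]
For each remaining $D$, Proposition \ref{prop:line}, Lemma \ref{lem:gauss} and (\ref{eq:AB}) show that the sum over $y$ is $O(N^\epsilon L^{-1}A^{-1/2}e^{-BD^2})$. Summing over these $D$ gives $O(N^\epsilon H/g^2)$ as well. This proves the claim.

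We have $dH=N$, $Q=NL$ and $dN\asymp N^{3/2}/L$. So (\ref{eq:sigma}) and the claim give
\[
|S^*(\beta,\gamma)|^2\ll N^{3/2+\epsilon}L^{-1/2}
\]
uniformly in $\beta$ and $\gamma$. By (\ref{eq:smooth}) and (\ref{eq:L}),
\[
S(\alpha,\beta,\gamma;N)\ll N^{3/4-1/28000+\epsilon},
\]
which proves the theorem.
\end{proof}

\end{document}
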